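\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem \ref{t-growth}}

\newcommand{\tri}{\mathcal{T}}
\newcommand{\sys}{\mathcal{S}}
\newcommand{\thin}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{Heegaard splittings have at most polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of genus $g$ Heegaard splittings of a closed orientable 3--manifold, counted up to homeomorphism, is bounded by a polynomial in $g$. The degree is at most the number of tetrahedra in any triangulation. Growth of the kind exhibited by Kobayashi in 1992 is therefore the fastest possible. The proof controls the weights of almost normal surfaces by finger moves, and compares a surface of least weight with a compatible family of normal tori.
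\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Every closed orientable 3--manifold $M$ splits into two handlebodies, and a basic problem is to say in how many ways. Write $h_M(g)$ for the number of genus $g$ Heegaard splittings of $M$ up to homeomorphism. Waldhausen proved that $h_{S^3}(g)=1$ \cite{W68}, and asked whether $h_M(g)$ is always finite \cite{W78}. It is, by work of Johannson for Haken manifolds \cite{Joh} and of Li for atoroidal ones \cite{Li07,Li11}.

Finiteness leaves open how fast $h_M$ can grow. Casson and Gordon found manifolds with irreducible splittings of unbounded genus. In 1992, Kobayashi constructed manifolds for which $h_M(g)$ exceeds a polynomial of any prescribed degree along a sequence of genera \cite{Kob}. Further families appear in \cite{LM,MSS}. To our knowledge it has remained open whether faster growth is possible. We show that it is not.

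\begin{theorem}\label{t-growth}
Let $M$ be a closed, connected, orientable 3--manifold that has a triangulation with $t$ tetrahedra. There is a constant $C$ such that $h_M(g)\le Cg^t$ for all $g\ge1$.
\end{theorem}

The closest earlier results need extra hypotheses. Li showed that $h_M$ is bounded when $M$ is irreducible and non-Haken \cite{Li06}. The effective proof of Colding and Gabai \cite{CG} places the strongly irreducible splittings of a hyperbolic manifold on finitely many negatively curved branched surfaces. For simple manifolds with boundary, Lackenby controls almost normal surfaces by angle structures \cite{L08}. One would expect to extract polynomial bounds from either method. Both depend on negative curvature, and neither applies in the presence of essential tori, where a single genus can contain infinitely many isotopy classes.

Our proof has features in common with the argument that Burton, Rubinstein and Tillmann devised for the Weber-Seifert space \cite[Theorem~1.2]{BRT}. Working in a 0--efficient triangulation, they apply a finger move to an incompressible surface of least weight, renormalise while keeping track of the weight, and play the surface off against a second, compatible one. Normal tori form an exceptional case. Our argument, which applies to compressible surfaces, has three steps:
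\begin{itemize}
\item Finger moves along compressing discs show that a Heegaard surface can be made almost normal with no more than a fixed loss in weight (Theorem~\ref{t-normalise}).
\item If the weight is large compared with the genus, Dirichlet's theorem supplies a compatible family of normal tori that is almost parallel to the surface (Lemma~\ref{l-approx}).
\item However heavy these tori are, they determine a cell decomposition of $M$ of bounded size. There are only finitely many such decompositions, and this yields a homeomorphism that lowers the weight (Proposition~\ref{p-redraw}).
\end{itemize}

\subsection{Definitions and key results}

Let $M$ be closed, connected, oriented and irreducible. Let $\thin\subset M$ be a closed, 2--sided, incompressible surface without sphere components. It may be empty or disconnected. The components of $M$ cut along $\thin$ are called \emph{regions}. A Heegaard surface of a region divides it into two compression bodies. It is \emph{strongly irreducible} if it has compressing discs on both sides and any two on opposite sides intersect.

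A \emph{system} $\sys$ consists of such a surface $\thin$ together with one strongly irreducible Heegaard surface in each of some collection of regions. The components of $\thin$ are \emph{thin} and the others are \emph{thick}. The system is \emph{almost normal} if its thin surfaces are normal and its thick surfaces are normal or almost normal. The \emph{weight} $\wt(K)$ of a 2--complex $K$ is the number of points in which it meets the 1--skeleton.

In Section~\ref{s-tori} we prove that, up to homeomorphism, weight is linear in genus:

\begin{theorem}\label{t-linear}
Let $\tri$ be a 0--efficient triangulation of a closed, oriented, irreducible 3--manifold $M\neq S^3$, and let $m\ge1$. There is a constant $C$ with the following property. Every system with at most $m$ components, each of genus at most $g$, is carried by an orientation-preserving homeomorphism of $M$ to an almost normal system of weight at most $Cg$.
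\end{theorem}

Section~\ref{s-count} deduces Theorem~\ref{t-growth} and the following corollary. Part (2) complements the counts of Dunfield, Garoufalidis and Rubinstein \cite{DGR}, which concern atoroidal manifolds.

\begin{corollary}\label{c-more}
Let $M$ and $t$ be as in Theorem~\ref{t-growth}.
\begin{enumerate}
\item If $M$ is hyperbolic, it has $O(g^t)$ isotopy classes of genus $g$ Heegaard splittings.
\item If $M$ is irreducible, it contains $O(g^t)$ closed, connected, 2--sided incompressible surfaces of genus at most $g$, up to homeomorphism of $M$.
\end{enumerate}
\end{corollary}

\section{Finger moves and almost normal systems}

\subsection{Triangulations}

Triangulations may be singular, as in \cite{JR}. We fix a triangulation $\tri$ of $M$ and write $\Gamma$ for its 1--skeleton. The letter $c$ denotes a constant depending only on $\tri$, whose value may change from line to line. All subsets and maps are tame.

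A \emph{cell decomposition} is obtained by gluing finitely many polyhedral balls along faces. Its \emph{size} is the number of tetrahedra in its barycentric subdivision. There are finitely many oriented cell decompositions of each size.

\subsection{Normal surfaces}

An \emph{almost normal} surface meets the tetrahedra in normal triangles and quadrilaterals, apart from one exceptional piece. This piece is an octagon, or a pair of normal discs joined by a tube parallel to an arc of an edge. If $\sys$ is an almost normal system, then $\bar\sys$ denotes the surface obtained by removing its tubes. The numbers of triangles, quadrilaterals and octagons of each type form the \emph{coordinate} of $\bar\sys$. It satisfies the matching equations and determines $\bar\sys$ up to normal isotopy. Weight and Euler characteristic are linear in the coordinate. Two surfaces are \emph{compatible} if together they use at most one type of quadrilateral or octagon in each tetrahedron.

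Such a surface cuts the edges of $\tri$ into \emph{segments} and the tetrahedra into \emph{pieces}. A piece lying between two parallel normal discs is a \emph{parallelity cell}, and the others are \emph{gut pieces}. The number of gut pieces is bounded in terms of $\tri$ and the number of exceptional pieces. Away from the closed gut pieces, the complement of the surface is an $I$--bundle whose fibres are parallel to the segments. This is the \emph{parallelity bundle}; compare \cite{L21}. We also use Kneser's lemma: the components of a 2--sided normal surface fall into at most $c$ families of parallel copies.

\subsection{0--efficiency}

A triangulation of a closed manifold is \emph{0--efficient} if every normal sphere is a vertex link. We need two results of Jaco and Rubinstein \cite[Section~5]{JR}.

First, a closed orientable manifold with a 0--efficient triangulation is irreducible, and the triangulation has one vertex unless the manifold is $S^3$. Second, crushing normal spheres expresses any closed orientable triangulated manifold as a connected sum of copies of $S^2\times S^1$, $\R P^3$ and $L(3,1)$ and of manifolds with 0--efficient triangulations. Crushing does not increase the total number of tetrahedra.

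Suppose that $\tri$ is 0--efficient with one vertex. A normal surface that omits some triangle type has no sphere component. It has no projective plane component either, since the double of one would be a normal sphere. Such a surface therefore has $\chi\le0$, and if it is 2--sided with $\chi=0$ then it is a union of tori.

\subsection{The work of Rubinstein and Stocking}

Rubinstein \cite{Rub} and Stocking \cite{Sto} showed that strongly irreducible Heegaard surfaces can be made almost normal. We need a version with a bound on the weight. A \emph{completion} of a system $\sys$ is a 2--complex formed by adding to $\sys$ one compressing disc in each compression body of each thick surface.

\begin{theorem}\label{t-normalise}
Let $\tri$ be any triangulation of a closed, orientable, irreducible 3--manifold $M\ne S^3$. If $K$ is a completion of the system $\sys$, in general position, then $\sys$ is isotopic to an almost normal system of weight at most $2\wt(K)$.
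\end{theorem}

The proof simplifies the intersection with the edges first and with the faces second. This outline is due to Thompson \cite{Tho} and Stocking, and our treatment is close to \cite{Bac,BDS,Johnson}. We give the details because the weight matters here.

Let $S$ be a closed 2--sided surface transverse to $\Gamma$, with no component a sphere or contained in a ball. A \emph{compression} of $S$ is a disc $D\subset M-\Gamma$ with $D\cap S=\partial D$, such that $\partial D$ bounds no disc in $S-\Gamma$. It is \emph{true} if $\partial D$ is essential in $S$, and \emph{false} otherwise. A \emph{bridge} is a disc whose boundary consists of two arcs, one being its intersection with $S$ and the other its intersection with $\Gamma$, the latter lying in the interior of an edge. The frontier of a neighbourhood of a bridge $E$, taken on the same side of $S$, is a false compression $\hat E$. Compressions and bridges are called \emph{$\Gamma$--discs}, and a \emph{$\Gamma$--isotopy} is an ambient isotopy preserving $\Gamma$.

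In the next lemma, $R$ is $M$ or a component of $M$ cut along a normal surface, and all discs and isotopies lie in $R$. Note that $R-\Gamma$ is irreducible, because $M-\Gamma$ is an open handlebody and every normal surface meets $\Gamma$.

\begin{lemma}\label{l-local}
Let $S$ be as above and lie in the interior of $R$.
\begin{enumerate}
\item If $S$ has no $\Gamma$--discs, then it is $\Gamma$--isotopic to a normal surface.
\item Suppose that $S$ is connected, separates $R$ and has compressions on both sides. If any two $\Gamma$--discs on opposite sides meet at a point outside $\Gamma$, then $S$ is $\Gamma$--isotopic to a normal or almost normal surface.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{chamber} is a component of the intersection of $R$ with an open tetrahedron. A circle in $S$ is \emph{trivial} if it bounds a disc in $S-\Gamma$. A \emph{local disc} is defined like a $\Gamma$--disc, with two changes: it must lie in one chamber, apart from its arc on $\Gamma$, and its interior may cross $S$ in trivial circles. Innermost disc exchanges turn a local disc into a $\Gamma$--disc with the same boundary, on the same side.

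Suppose that $S$ is transverse to the faces. If an innermost circle of $S$ in a face is trivial, replace the disc it bounds in $S$ by a push-off of the disc it bounds in the face. This is a $\Gamma$--isotopy. It destroys no local disc, since the boundary of a local disc cannot lie in the discarded disc. It also creates none, since a local disc for the new surface can be moved off the new cap and then meets the discarded disc only in trivial circles. A non-trivial innermost circle gives a local disc as close to the face as we please. Once there are no circles, so does an outermost arc with both ends on one edge.

If there are no local discs, we can thus make $S$ meet the faces in normal arcs. Every component of $S$ in a chamber is then a disc meeting each edge at most once. Otherwise an innermost boundary curve of a non-disc component, or an outermost pair of points of one disc on an edge, would give a local disc. This proves (1).

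For (2), observe that a compression becomes local when it is shrunk into a chamber. So there is a generic isotopy $S_u$, fixed near $\Gamma$, that begins with a local disc on one side and ends with a local disc on the other. Having a local disc on a given side is an open condition on $u$. Hence some $S_u$, which we rename $S$, has local discs on neither side or on both.

\emph{Neither side.} If $S$ is transverse to the faces, we finish as in (1). Otherwise it has a single tangency with a face. Replace this face by two nearby copies with the same edges, and apply the argument of (1) outside the slab between them. Both copies now meet $S$ in normal arcs. Normal arcs are determined by their endpoints, so the tangency was not a saddle between two different arcs. Each component of $S$ in the slab was therefore planar, with at most one boundary curve meeting $\Gamma$. Those that survive the removal of circles are discs, and so $S$ is normal.

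\emph{Both sides.} Perturb $S$ to be transverse to the faces, and take local discs $D_1$ and $D_2$ on opposite sides. Their boundaries meet, so they lie on a single component $Q$ of $S$ in a chamber. The boundary of every local disc meets $\partial D_1$ or $\partial D_2$ outside $\Gamma$. This rules out local discs close to the faces, so we can make $S$ meet the faces in normal arcs. Trivial circles now bound discs within their chambers, so we may take $D_1$ and $D_2$ to be $\Gamma$--discs. In all other chambers $S$ is normal.

Suppose first that some component in the chamber of $Q$ is not a disc. The boundary curves of the non-disc components cut the boundary sphere of the chamber into a tree of subsurfaces. Each leaf is a disc. Pushed into the chamber and around the disc components, it gives a compression whose boundary is as close to the sphere as we please. These \emph{leaf compressions} are disjoint, so they all lie on one side, say that of $D_1$. Then $\partial D_2$ meets all of them. It follows that $D_2$ is a bridge, that there are exactly two leaves, and that the arc $\beta=D_2\cap\Gamma$ joins their boundaries. Hence $Q$ is the only non-disc component, and its two boundary curves cobound an annulus $A$ in the sphere.

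Push $A$ into the chamber, around the disc components, and boundary-compress it along $D_2$. This gives a disc on the side of $D_2$ that misses leaf compressions taken close enough to the sphere. It is therefore not a compression, and its boundary bounds a disc in $Q$. So $Q$ is parallel to $A$; that is, $Q$ consists of two discs joined by a thin tube along $\beta$. Remove the tube. If any disc in the chamber met an edge twice, an outermost pair of points would give a bridge missing the tube. Outside $\Gamma$, this bridge would miss both a meridian disc of the tube and a small bridge along $\beta$. These lie on opposite sides of $S$, which is a contradiction. Thus $S$ is almost normal.

Suppose finally that all components in the chamber of $Q$ are discs. Then $D_1$ and $D_2$ are bridges, and $\partial Q$ has length at least eight. A normal curve of length at least eight has, on each of its sides, an arc of an edge joining two of its points. If another disc had such a boundary, an outermost pair of points on its side away from $Q$ would give a bridge disjoint from $Q$. So the other discs are normal. If $\partial Q$ had length greater than eight, it would meet some edge in three consecutive points. These would give two bridges on opposite sides meeting only in the middle point. Hence $Q$ is an octagon.
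\end{proof}

\subsection{Proof of Theorem \ref{t-normalise}}

Isotope $K$ to minimise its weight. Suppose that $\thin$ has a compression $D$. It is false, so together with a disc $\Delta\subset\thin$ meeting $\Gamma$ it bounds a ball whose interior misses $\thin$. Push the part of $\Gamma$ in this ball through $\Delta$, into a thin collar on the other side. The collar misses $K$, so the weight drops. Hence $\thin$ has no $\Gamma$--discs, and by Lemma~\ref{l-local} we may assume that it is normal.

Let $H$ be the thick surface in a region $R$, with discs $D_1,D_2\subset K$ on sides 1 and 2. Put $w_0=\wt(H)+2\max_i\wt(D_i)$. It suffices to isotope $H$ in $R$ to a normal or almost normal surface of weight at most $w_0$.

Consider surfaces $S$ isotopic to $H$ in $R$, with their sides numbered accordingly. None lies in a ball, since compression bodies are irreducible and $M\ne S^3$. So a false compression $D$ of $S$, together with a disc $\Delta_D\subset S$, bounds a ball whose interior misses $S$. The surface $S/D=(S-\Delta_D)\cup D$ is isotopic to $S$ and has smaller weight.

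We assign \emph{colours} by induction on weight. A true compression has the number of its side as its colour. A false compression $D$ has the colour of $S/D$, if $S/D$ has one. The surface $S$ has colour $i$ if it has compressions and they all have colour $i$. Colours are invariant under $\Gamma$--isotopy.

We claim that some surface of weight at most $w_0$ has no colour. Suppose otherwise. Choose an arc in $D_1$ from its boundary to a point of $\Gamma$, and perform a finger move, pushing $H$ along this arc and across $\Gamma$. The new surface $H'$ has weight $\wt(H)+2$, and what remains of $D_1$ meets $\Gamma$ in one point fewer. A bridge $E$ undoes the move, so $H=H'/\hat E$, and $H$ and $H'$ have the same colour. After $\wt(D_1)$ such moves the disc is a true compression on side 1. Hence $H$ has colour 1. By symmetry it also has colour 2, and the claim follows.

Let $S$ be a surface of least weight that has no colour. If it has no compressions, Lemma~\ref{l-local}(1) finishes the proof. Otherwise all its compressions are coloured and both colours occur. We verify the hypothesis of Lemma~\ref{l-local}(2) in three steps.

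\emph{Disjoint compressions $D$ and $E$ have the same colour.} If both are true, this is strong irreducibility. If $D$ is true and $E$ is false, then $D$ is a true compression of $S/E$ on the same side, and $S/E$ has a colour. Suppose that both are false. If $\Delta_D$ and $\Delta_E$ are disjoint, then $(S/D)/E=(S/E)/D$, and this surface has the colour of both $S/D$ and $S/E$. Otherwise we may assume that $\Delta_D\subset\Delta_E$. If the disc bounded by $\partial E$ in $S/D$ meets $\Gamma$, then $S/E=(S/D)/E$. If it does not, then $S/D$ and $S/E$ are $\Gamma$--isotopic, because $R-\Gamma$ is irreducible. In each case the colours agree.

\emph{Compressions on the same side have the same colour.} Surgery along innermost circles and outermost arcs joins any two by a sequence of compressions in which consecutive terms are disjoint. It follows that $S$ has compressions on both sides, and that the two sides have different colours.

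\emph{Any two $\Gamma$--discs on opposite sides meet outside $\Gamma$.} If they were disjoint, we could replace each bridge $E$ by $\hat E$ and contradict the first two steps. The only other way for them to meet just in $\Gamma$ is as bridges $E$ and $E'$ with one common endpoint. Then $S/\hat E$ and $S/\hat E'$ are $\Gamma$--isotopic, so $\hat E$ and $\hat E'$ have the same colour. This is again a contradiction.

Lemma~\ref{l-local}(2) now applies to $S$. \qed

\section{Cell decompositions of bounded size}

Cutting along a heavy normal surface produces many cells, but almost all of them are parallelity cells. In this section we merge these into boundedly many. The first lemma lets us pass from the merged cells back to finer ones. Its bound does not depend on the size of the graph $G$.

\begin{lemma}\label{l-squeeze}
Let $K$ be a compact 2--complex in general position in a 3--manifold with a cell decomposition. For each cell $\sigma$, let $\kappa(\sigma)$ be the number of points in which $K$ meets the edges of $\sigma$, counted with multiplicity. Let $G$ be a finite graph, each open edge of which lies in an open cell. Then $K$ can be isotoped, preserving all cells and fixing the 1--skeleton, so that each edge of $G$ lying in $\sigma$ meets $K$ at most $2\kappa(\sigma)$ times.
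\end{lemma}

\begin{proof}
We move $G$ instead of $K$. In a 2--cell $\sigma$, choose a concentric disc that contains all of $G$ in the interior of $\sigma$ except for radial end arcs. Shrink it to a tiny disc near a corner, where it misses $K$, and let the end arcs run to it parallel to $\partial\sigma$. Each end arc then meets $K$ at most $\kappa(\sigma)$ times.

Now let $\sigma$ be a 3--cell. Every vertex of $G$ on $\partial\sigma$ can be joined to a chosen corner by a path in $\partial\sigma$ meeting $K$ at most $\kappa(\sigma)$ times. Shrink a concentric ball to a tiny ball near that corner. Let the radial end arcs follow these paths through a thin collar of $\partial\sigma$, descending monotonically, so that they form a braid. The new position of $G$ is the image of the old one under a homeomorphism of $\sigma$ fixing its boundary. By Alexander's trick, this is realised by an isotopy.
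\end{proof}

\begin{lemma}\label{l-disc}
Every almost normal system has a completion in which each added disc meets every segment and every normal arc at most $c$ times.
\end{lemma}

The point is that $c$ does not depend on the genus.

\begin{proof}
Let $W$ be a compression body of a thick surface. It contains at most $c$ gut pieces. One may be a solid torus, which we cut into a ball. Let $P$ be the base of the parallelity bundle of $W$. It has at most $c$ boundary edges. It has no closed component, because $W$ has compressible boundary and so is not an $I$--bundle over a closed surface.

In each component of $P$, join the boundary circles by a tree of edge paths. What remains is the interior of a surface $Q$ with one boundary circle. If $Q$ is a disc, regard the bundle over it as a single 3--cell. Otherwise shrink $Q$ slightly, and choose a non-separating arc $a\subset Q$ that crosses each edge at most twice.

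Let $W_0$ be obtained from $W$ by deleting the bundles over the non-disc surfaces $Q$, and let $A\subset\partial W_0$ be the union of the annuli along which they were attached. Let $W_1$ be $W_0$ together with thin neighbourhoods of the vertical rectangles over the arcs $a$. Treating each unbranched edge path in the trees as one edge, we obtain a cell decomposition of $W_1$ of size at most $c$. It cuts each segment and normal arc into at most $c$ arcs.

Call a properly embedded disc $E\subset W_0$ \emph{useful} if
\begin{enumerate}
\item[(i)] $\partial E$ misses $A$ and bounds no disc in $\partial W_0-A$, or
\item[(ii)] $\partial E$ meets $A$ in a single spanning arc.
\end{enumerate}

A useful disc exists. Indeed, suppose that there is none of type (i). If a component of $A$ were compressible in $W$, it would be compressible in $W_0$, and both its boundary circles would bound discs in $\partial W_0-A$. By irreducibility, $W$ would be an $I$--bundle over a closed surface. So $A$ is incompressible. A compressing disc for $\partial W$ that meets $A$ minimally must then meet it, and only in spanning arcs. An outermost subdisc cannot lie in the bundle over $Q$, so it has type (ii).

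Any useful disc gives a compressing disc for $\partial W$ that lies in $W_1$. A disc of type (i) is one already. Otherwise its boundary would bound a disc in $\partial W$ containing a component of the horizontal boundary over some $Q$. Then $Q$ would be a M\"obius band, and $W$ would contain a projective plane. Given a disc of type (ii), attach two parallel copies of it to the two ends of the rectangle over $a$. The result meets some loop in the zero section over $Q$ exactly once. It is thus non-separating, and hence a compressing disc.

This construction depends only on $W_1$, its cell decomposition and its subcomplexes $W_0$ and $A$. There are finitely many possibilities for these, so we may fix one disc for each. It meets the edges of the decomposition at most $c$ times, and its boundary lies on the thick surface because the rest of $\partial W$ is incompressible. Now apply Lemma~\ref{l-squeeze} to the graph formed by the segments and normal arcs.
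\end{proof}

The next proposition is the source of our homeomorphisms. Its constant does not depend on the weight of $Y$.

\begin{proposition}\label{p-redraw}
Let $Y$ be a non-empty normal surface consisting of 2--sided tori, no two of them parallel copies. Let $K$ be a 2--complex in general position that meets each normal arc of $Y$ at most $p$ times and each segment of $Y$ at most $q$ times. Then there is an orientation-preserving homeomorphism $\varphi$ of $M$ with
\[ \wt(\varphi(K))\le c\,\bigl(p\wt(Y)+q\bigr). \]
\end{proposition}

\begin{proof}
We build a cell decomposition of $M$ of size at most $c$ whose edges satisfy this bound. The main issue is to cut $Y$ into discs by paths that do not twist around one another when seen from opposite ends of the parallelity bundle. Shortest paths have this property.

Give each type of normal disc a smooth metric that is flat near the boundary, with geodesic sides of length one and with angle $2\pi/d$ at each corner on an edge of degree $d$. Then $Y$ is a smooth Riemannian surface of injectivity radius at least $1/c$. In particular, each normal arc is a union of at most $c$ shortest paths. Recall that a proper subarc of a shortest path is the unique shortest path between its endpoints. Hence two shortest paths meet in a connected set or in just their two endpoints.

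Let $\Lambda$ be the union of the normal arcs of $Y$ that lie on gut pieces; there are at most $c$ of them. By Kneser's lemma $Y$ has at most $c$ components. In each one, choose a base point and a shortest path from it to every arc of $\Lambda$ in that component. Choose also two based loops that generate the mod 2 homology, each made of three shortest paths. Such loops exist, since any loop can be cut into short pieces whose ends are joined to the base point.

Let $G$ be the union of $\Lambda$ and all these paths. It is a union of at most $c$ shortest paths, and so is a graph with at most $c$ edges. In each torus it is connected and carries the mod 2 homology. Therefore it cuts $Y$ into discs.

Thicken $Y$ to a thin product $Y\times I$, divide this into cells along $G\times I$, and copy $G$ to both ends. Outside $Y\times I$, the horizontal boundary of the parallelity bundle is an open set $Y_h\subset Y\times\partial I$ whose frontier lies in the copies of $\Lambda$. Exchanging the ends of the fibres defines a free involution $\iota$ of $Y_h$ that preserves lengths of paths.

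The set $G\cap Y_h$ is a union of at most $c$ subarcs of shortest paths. Let $\alpha$ and $\beta$ be two of them, possibly equal, and suppose that $\alpha$ meets $\iota\beta$ at points $y$ and $z$. Then
\[ d(y,z)\le \operatorname{length}\bigl((\iota\beta)[y,z]\bigr)=d(\iota y,\iota z)\le \operatorname{length}\bigl(\iota(\alpha[y,z])\bigr)=d(y,z). \]
So $(\iota\beta)[y,z]$ is also a shortest path. As before, $\alpha\cap\iota\beta$ is connected or consists of two points. Hence $G\cup\iota(G\cap Y_h)$ is a graph with at most $c$ edges.

Each complementary component of this graph in $Y_h$ is a component of the intersection of two open discs in a torus, and so is an open disc. The fibres meeting it form an open 3--cell. These cells, the cells of $Y\times I$ and the gut pieces, with their faces subdivided accordingly, give a cell decomposition $\mathcal A$ of $M$ of size at most $c$.

We compare $\mathcal A$ with the fine decomposition given by cutting $\tri$ along $Y\times\partial I$. An edge of $\mathcal A$ in $Y\times\partial I$ is part of a shortest path or of its image under $\iota$. It meets each normal arc in at most $c$ components. It is thus a union of at most $c\wt(Y)$ arcs, each lying in a normal disc or normal arc, where $\kappa\le4p$. Every other edge of $\mathcal A$ lies in a single open cell of the fine decomposition, where $\kappa\le c(p+q)$. By Lemma~\ref{l-squeeze}, we may isotope $K$ to meet each edge of $\mathcal A$ at most $c(p\wt(Y)+q)$ times.

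Finally, there are only finitely many oriented cell decompositions of size at most $c$. For each that is homeomorphic to $M$ preserving orientation, fix once and for all such a PL homeomorphism. The preimage of $\Gamma$ is then a graph with at most $c$ edges, each lying in an open cell. Apply Lemma~\ref{l-squeeze} to this graph in $\mathcal A$, and let $\varphi$ be the resulting isotopy followed by the fixed homeomorphism.
\end{proof}

\section{Compatible normal tori}\label{s-tori}

In this section we prove Theorem~\ref{t-linear}, and $c$ may depend on $m$ as well as on $\tri$. By Theorem~\ref{t-normalise}, the given system has almost normal images under orientation-preserving homeomorphisms. Let $\sys$ be one of least weight $w$, and let $x$ be the coordinate of $\bar\sys$. We will choose large constants $n$, $N\ge n$ and $C$, in this order, and derive a contradiction from $w>Cg$.

\subsection{Approximation by tori}

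That only tori can make a surface of bounded genus heavy is the starting point of \cite{Li11}. We need tori that follow the surface closely. Write $\|\cdot\|$ for the $\ell^1$ norm.

\begin{lemma}\label{l-approx}
For each $N$ there is $C$ such that the following holds if $w>Cg$. There are a non-empty 2--sided normal surface $V$, consisting of tori and compatible with $\bar\sys$, and a real number $\lambda\ge N$, such that the coordinate $v$ of $V$ satisfies
\[ \|x-\lambda v\|\le\rho, \qquad\text{where } \rho=\lambda/N. \]
\end{lemma}

\begin{proof}
The surface $\bar\sys$ has at most $2m$ components and at most $m$ octagons, and $|\chi(\bar\sys)|\le cg$. Discard its vertex linking components. The remaining coordinate $x'$ omits some triangle type. Write $x'$ as a non-negative combination of the primitive integral vectors on the extreme rays of the cone of non-negative solutions supported in the support of $x'$. These vectors come from a finite set depending only on $\tri$.

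The vectors that use an octagon have coefficients at most $m$. The others represent normal surfaces with $\chi\le0$, by 0--efficiency. Those with $\chi<0$ therefore have coefficients at most $cg$. Doubling the remaining vectors, we obtain
\[ x=f+\sum_{i=1}^d a_iu_i,\qquad \|f\|\le cg,\quad a_i\ge0,\quad d\le c, \]
where each $u_i$ is an even normal coordinate with $\chi=0$ and $\|u_i\|\le c$.

If $C$ is large then $a=\max a_i\ge w/c$. For any positive integer $L$, Dirichlet's theorem gives integers $1\le r\le L^d$ and $b_i\ge0$ with $|ra_i/a-b_i|<1/L$. Put $\lambda=a/r$ and $v=\sum b_iu_i\neq0$. Then
\[ \|x-\lambda v\|\le cg+c\lambda/L \qquad\text{and}\qquad \lambda\ge Cg/(cL^d). \]
Choosing $L$ and then $C$ large gives the required inequalities. The vector $v$ is even, has $\chi=0$ and omits a triangle type, so it represents a 2--sided union of tori.
\end{proof}

We now position $V$. Number the points of $\sys$ along each edge of $\tri$, and put the $i$th point of $V$ on that edge just after point number $\lfloor\lambda(i-\frac12)\rfloor$ of $\sys$. Take all normal arcs to be straight. The number of points of $\sys$ on an edge, or of arcs or discs of $\bar\sys$ of one type, differs by at most $c\rho$ from $\lambda$ times the corresponding number for $V$. For large $N$ we therefore have the following.
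\begin{enumerate}
\item[(P1)] Each segment of $V$ meets $\sys$ at most $2\lambda$ times.
\item[(P2)] Let $D$ be a normal disc of $V$, with a transverse orientation. A point of $\sys$ displaced by $s$ places from a corner of $D$, where $|s|\le\lambda/4$, is a corner of a disc of $\bar\sys$ of the same type as $D$. The other corners of this disc are displaced from those of $D$ by $s$ plus errors that are independent of $s$ and have size at most $c\rho$.
\end{enumerate}
In particular, each normal arc of $V$ crosses $\sys$ at most $c\rho$ times. Note also that $\lambda\wt(V)\le cw$.

\subsection{The exceptional case: a light torus}

Suppose that some component $Y_0$ of $V$ has weight at most $n$. We unwind $\sys$ by a Dehn twist along $Y_0$, as in \cite{Li11}. There are finitely many normal tori of weight at most $n$; fix an identification of each with $\R^2/\Z^2$. Let $c'$ denote constants that may also depend on $n$.

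By (P2), $Y_0$ has a product neighbourhood $Y_0\times[-\lambda/5,\lambda/5]$ whose fibres run across stacks of parallel discs of $\bar\sys$, and whose second coordinate $h$ counts the points of $\sys$ along the edges. In it, $\bar\sys$ is given by
\[ h-\theta(y)\in\Z. \]
Here $\theta$ is a function on the universal cover $\R^2$, obtained by summing the errors in (P2) from a base vertex and interpolating over the discs. It changes by integer constants under deck transformations, and varies by at most $c\rho$ over each normal disc. So $\theta=\ell+u$, where $\ell$ is linear with integer coefficients of size at most $c'\rho$, and $u$ is periodic with $|u|\le c'\rho$.

Replace $h$ by $h-u$. The system has at most $m$ tubes, each thin and joining adjacent sheets. So if $N$ is large in terms of $n$, there is a product $U=Y_0\times[h_0,h_1]$ that misses the tubes, has $h_1-h_0\ge\lambda/c$, and meets $\sys$ in the set where $h-\ell(y)\in\Z$.

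If $\ell=0$, then $U$ contains more than $m$ components of $\sys$ when $N$ is large, which is impossible. Otherwise choose $\gamma\in\Z^2$ such that $k=\ell(\gamma)$ satisfies $0<k\le c'\rho$. For large $N$ we have $k<h_1-h_0$. So there is an increasing homeomorphism $\psi$ of $\R$ with $\psi(h)=h$ for $h\le h_0$ and $\psi(h)=h-k$ for $h\ge h_1$. The map
\[ (y,h)\longmapsto\Bigl(y+\frac{\psi(h)-h}{k}\,\gamma,\ h\Bigr) \]
is the identity on $\partial U$, and extends to an orientation-preserving homeomorphism of $M$. It carries $\sys\cap U$ to the set where $\psi(h)-\ell(y)\in\Z$. The new surface is still transverse to the fibres, so it meets the stacks in normal discs, and it has $k$ fewer points on each fibre. It is an almost normal system of weight $w-k\wt(Y_0)$. This contradicts the choice of $\sys$.

\subsection{The general case: all tori are heavy}

Now suppose that every component of $V$ has weight greater than $n$. Form $Y$ by keeping one torus from each family of parallel copies in $V$. If a family has $k$ members then $kn\le\wt(V)$, and so $k\lambda\le cw/n$. The interior of a segment of $Y$ meets $V$ in at most two blocks of consecutive points, each block belonging to a single family. By (P1), every segment of $Y$ meets $\sys$ at most $cw/n$ times.

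Let $K$ be the completion of $\sys$ given by Lemma~\ref{l-disc}. The system cuts the normal arcs of $Y$ into subarcs, each lying in a polygon of a face. By Lemma~\ref{l-squeeze}, applied inside the compression bodies, we may assume that the added discs meet each subarc at most $c$ times. Since $\rho\ge1$, the complex $K$ then meets each normal arc of $Y$ at most $c\rho$ times, and each segment of $Y$ at most $cw/n$ times. Moreover,
\[ \rho\wt(Y)\le\lambda\wt(V)/N\le cw/n. \]

Proposition~\ref{p-redraw} gives an orientation-preserving homeomorphism $\varphi$ with $\wt(\varphi(K))\le cw/n$. By Theorem~\ref{t-normalise}, $\varphi(\sys)$ is isotopic to an almost normal system of weight at most $2cw/n$. The constant $c$ here does not depend on $n$, $N$ or $C$. Choosing $n>2c$ contradicts the minimality of $w$.

With this $n$, choose $N$ as required above, and then $C$ as in Lemma~\ref{l-approx}. Both cases are then impossible, which proves Theorem~\ref{t-linear}. \qed

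\section{The growth of Heegaard splittings}\label{s-count}

We count splittings with the two handlebodies ordered, and up to orientation-preserving homeomorphism. This can only increase $h_M(g)$. We use the following standard results.

\begin{itemize}
\item Every Heegaard splitting of $M$ is a connected sum of splittings of its prime summands \cite{Hak}. A reducible splitting of an irreducible manifold is stabilised \cite{W68}.
\item The manifolds $S^3$ and $S^2\times S^1$ and the lens spaces have finitely many unstabilised splittings \cite{W68,BO}.
\item An irreducible splitting of genus $g\ge2$ of an irreducible manifold is the amalgamation of a system with a thick surface in every region \cite{ST94}. All components have genus at most $g$. The two compression bodies of each region are labelled \emph{lower} and \emph{upper}. The regions can be ordered so that each thin surface lies in the upper body of one region and the lower body of a later one. The amalgamation is determined up to isotopy by the labelled system, and may be performed in stages \cite{Sch,L08}.
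\item Let $F$ be a closed orientable surface of genus $k\ge1$. An unstabilised splitting of $F\times I$ is either a level surface, or the genus $2k$ surface formed from two levels and a vertical tube \cite{ST93}.
\end{itemize}

\begin{lemma}\label{l-few}
Let $M$ be irreducible. The systems arising as above from irreducible splittings of $M$ have a bounded number of components.
\end{lemma}

\begin{proof}
Consider a region homeomorphic to $F\times I$. Its thick surface is unstabilised and compressible, so it is of the second kind. Both boundary components therefore lie in the same compression body.

Suppose that three such regions occur in a row, with union $F\times I$. After possibly exchanging upper and lower, the two outer regions have their boundaries in their upper bodies, and the middle region has its boundary in its lower body. We may then place these three regions first in the order. Amalgamating them gives a splitting of $F\times I$ of genus $3(2k)-2k=4k$, which is stabilised. So the splitting of $M$ is stabilised, which is a contradiction.

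Kneser--Haken finiteness now bounds the number of thin surfaces, and hence the number of regions.
\end{proof}

\begin{lemma}\label{l-count}
Let $\tri$ be a one-vertex triangulation with $t$ tetrahedra, and fix $m$ and $C$. There are $O(g^t)$ isotopy classes of almost normal systems with at most $m$ components and weight at most $Cg$.
\end{lemma}

\begin{proof}
The surface $\bar\sys$ has at most one non-zero quadrilateral coordinate in each tetrahedron, and this is at most $Cg$. It has at most $m$ octagons. Since the vertex link is connected, the matching equations determine the triangle coordinates from these data up to a common additive constant. The least triangle coordinate is the number of vertex linking components, which is at most $2m$. So there are $O(g^t)$ choices for $\bar\sys$.

Each tube is parallel to a segment of $\bar\sys$. Tubes can be slid within a component of the parallelity bundle without changing the isotopy class of $\sys$. Every component of that bundle either abuts a gut piece or is a whole component of $M-\bar\sys$. So there are boundedly many components, and boundedly many segments on gut pieces. Hence there are boundedly many choices for the tubes.
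\end{proof}

\begin{maintheorem}
Let $M$ be a closed, connected, orientable 3--manifold that has a triangulation with $t$ tetrahedra. There is a constant $C$ such that $h_M(g)\le Cg^t$ for all $g\ge1$.
\end{maintheorem}

\begin{proof}
For a prime manifold $M'$, let $u_{M'}(g)$ be the number of its unstabilised splittings of genus at most $g$. This is bounded if $M'$ is $S^3$, $S^2\times S^1$ or a lens space.

Suppose that $M'$ is none of these and has a 0--efficient triangulation with $t'$ tetrahedra. Each unstabilised splitting is irreducible of genus at least two. By Lemma~\ref{l-few}, it is the amalgamation of a labelled system with boundedly many components, each of genus at most $g$. By Theorem~\ref{t-linear}, an orientation-preserving homeomorphism makes this system almost normal of weight $O(g)$. It has boundedly many labellings, so Lemma~\ref{l-count} gives $u_{M'}(g)=O(g^{t'})$.

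By crushing, $M$ is a connected sum of prime manifolds $M_i$, each of which either is on the list above or has a 0--efficient triangulation with $t_i$ tetrahedra, where $\sum t_i\le t$. A genus $g$ splitting of $M$ is obtained by stabilising a connected sum of unstabilised splittings of the $M_i$. It is determined up to homeomorphism by these splittings and by $g$. Therefore
\[ h_M(g)\le\prod_i u_{M_i}(g)=O(g^t). \qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-more}]
A closed hyperbolic 3--manifold has finite mapping class group \cite{GMT}, so (1) follows from Theorem~\ref{t-growth}. For (2), we may assume that $M$ is not $S^3$ or a lens space. It then has a 0--efficient triangulation with at most $t$ tetrahedra. An incompressible surface is a system with one thin component and no thick ones, so Theorem~\ref{t-linear} and Lemma~\ref{l-count} apply.
\end{proof}

We close with some remarks on the scope of the proof.

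\begin{itemize}
\item The argument does not use the finiteness theorems of Johannson and Li, the torus decomposition or geometrisation. Essential and compressible tori are treated in the same way.
\item The exponent is explicit but the constant is not. It depends on the homeomorphisms fixed at the end of the proof of Proposition~\ref{p-redraw}, and we have not estimated it.
\item Kobayashi's examples show that the exponent cannot be bounded independently of $M$. For a given manifold, $t$ will usually be far from optimal; in the irreducible non-Haken case the true exponent is zero \cite{Li06}. We do not determine the exact order of growth of $h_M$.
\end{itemize}

\end{document}
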